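\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\lab}{lab}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}


\begin{document}

\title{Hyperbolic groups, simplicial volume, and enlargeability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\geq 4$ we construct closed manifolds with Gromov hyperbolic fundamental group and positive simplicial volume which are not enlargeable, and not even area-enlargeable. The fundamental groups are quotients of real hyperbolic lattices. They retain the higher rational homology of the lattice, but their unitary representations have a spectral gap so large that no homology class of low degree is detected by a sparse cocycle on a covering space.
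\end{abstract}

\maketitle

\section{Introduction and statement of results}

This paper compares two ways in which a closed manifold can be large. One is enlargeability, which asks for contracting maps from covering spaces onto spheres. The other is positivity of the simplicial volume. Manifolds of negative curvature have both properties, and tori show that the first does not imply the second. We prove that the second does not imply the first, even when the fundamental group is hyperbolic.

\subsection*{Enlargeability}

All closed manifolds in this paper are smooth, connected and oriented. The following notions are due to Gromov and Lawson~\cite{GL1,GL2}.

\begin{defn}
A closed Riemannian $n$-manifold $M$ is \emph{enlargeable} if, for each $\epsilon>0$, some connected Riemannian covering $\overline M$ of $M$ has a smooth map $f\colon\overline M\to S^n$ to the unit sphere such that $f$ is constant off a compact set, $\deg f\neq0$, and $\|df\|\leq\epsilon$ everywhere. It is \emph{area-enlargeable} if this holds with the last condition replaced by $\|\Lambda^2df\|\leq\epsilon$.
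\end{defn}

Neither property depends on the metric, and the first implies the second. We allow arbitrary coverings, finite or infinite, and impose no spin condition on them. Our negative results therefore also apply to the more restrictive versions of the definition.

\subsection*{Simplicial volume and hyperbolic groups}

A closed manifold $M$ is \emph{rationally essential} if the image of $[M]$ in $H_n(\pi_1(M);\Q)$ is non-zero. Positive simplicial volume implies this~\cite{GrV}, and so does enlargeability~\cite{HS1,HS2}. Brunnbauer and Hanke~\cite{BH} showed that enlargeability depends only on that image. They also found rationally essential manifolds which are not enlargeable. Their construction is based on Higman's group, which contains Baumslag--Solitar subgroups.

This leaves two questions about the role of negative curvature. Is every manifold of positive simplicial volume enlargeable? Is this so at least if the fundamental group is hyperbolic? By a theorem of Mineyev~\cite{Min}, the second question asks whether essentialness and enlargeability coincide for manifolds with hyperbolic fundamental group. To our knowledge neither question has been answered in the literature. Our main result gives a negative answer to both.

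\begin{thm}\label{t:main}
For every $n\geq4$ there is a hyperbolic group $\Gamma$ with $H_n(\Gamma;\Q)\neq0$ such that no closed $n$-manifold with fundamental group $\Gamma$ is area-enlargeable.
\end{thm}

\begin{cor}\label{c:main}
For every $n\geq4$ there is a closed stably parallelizable $n$-manifold with hyperbolic fundamental group and positive simplicial volume which is neither enlargeable nor area-enlargeable.
\end{cor}

The range of dimensions is optimal. In dimensions two and three, a closed manifold of positive simplicial volume has a map of degree one to a non-positively curved manifold, by geometrization and~\cite{Leeb}, and so it is enlargeable.

The manifolds of Corollary~\ref{c:main} are spin and rationally essential. Since hyperbolic groups satisfy the Baum--Connes conjecture~\cite{MY}, their Dirac operators have non-zero index in $K_n(C^*_{red}\Gamma)$. Thus, already for hyperbolic groups, this index obstructs positive scalar curvature on essential manifolds to which the enlargeability obstruction does not apply. We note that our groups contain torsion, so that the manifolds are not aspherical.

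\subsection*{Spectral gaps and sparse cocycles}

To prove Theorem~\ref{t:main} one has to control all subgroups of $\Gamma$ at once. We do this through a spectral gap.

Let $X=G\backslash\HH^d$ be a closed manifold of constant curvature $-1$, with $d\geq2$. Fix $o\in\HH^d$, and put
\[
 |g|=\dist(o,go),\qquad B(r)=\{g\in G : |g|\leq r\}.
\]
Let $\nu_r$ be the uniform probability measure on the finite symmetric set $B(r)$. For a unitary representation $\pi$ of $G$, the average $\pi(\nu_r)$ is a self-adjoint contraction.

\begin{thm}\label{t:quotient}
There is an absolute constant $\kappa>0$ with the following property. For every $X=G\backslash\HH^d$ and all sufficiently large $r$, there is an epimorphism $G\to\Gamma$ onto a hyperbolic group such that
\begin{enumerate}
\item $H_n(G;\Q)\to H_n(\Gamma;\Q)$ is an isomorphism for all $n\geq3$, and
\item $\|\pi(\nu_r)\|\leq|B(r)|^{-\kappa}$ for every unitary representation $\pi$ of $\Gamma$ without non-zero invariant vectors.
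\end{enumerate}
\end{thm}

The point is that $\kappa$ does not depend on $d$. As $|B(r)|$ is comparable to $e^{(d-1)r}$, any prescribed exponential rate is achieved in high enough dimension.

A connected covering $Y=H\backslash\HH^d$ of $X$ has the set of sheets $S=H\backslash G$, on which $G$ acts from the right. Let $\theta_r(Y)$ be the norm of $\nu_r$ on the orthogonal complement of the invariant vectors in $\ell^2(S)$. If $S$ is infinite, this complement is all of $\ell^2(S)$. We fix a smooth triangulation of $X$ and lift it to $Y$.

\begin{thm}\label{t:sparse}
Let $1\leq n\leq d-3$. There is a constant $C=C(X,n)$, and for each $r\geq C$ there is a $\delta>0$, such that the following holds for every connected covering $Y\to X$ with
\[
 \theta_r(Y)\leq C^{-1}e^{-(n+1)r}.
\]
If $c$ is a finitely supported rational simplicial $n$-cocycle on $Y$ with $|\supp c|\leq\delta|S|$, then $[c]=0$ in $H^n_c(Y;\Q)$.
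\end{thm}

For infinite coverings the bound on the support is vacuous. Theorem~\ref{t:main} will follow because area-enlargeability produces cocycles of just this kind whose classes do not vanish.

Both of these theorems build on earlier ideas. Labelling an expander at random, and comparing walks on the graph with random walks on the group, is the method of Gromov~\cite{GrR} and Silberman~\cite{Sil} for obtaining quotients with property~(T); see also~\cite{AD}. We need a rate that is uniform in the dimension, and obtain it from Ramanujan graphs whose degree is a fixed power of $|B(r)|$.

For infinite coverings, Theorem~\ref{t:sparse} is a form of the vanishing of homology above the critical exponent, due to Kapovich~\cite{Kap}; see also~\cite{CMW}. For finite coverings, the closest work is that of Fr\k{a}czyk and Lowe~\cite{FL}. They play a spectral gap against the volume growth of minimal submanifolds, and show that small cycles of codimension at most two in octonionic hyperbolic manifolds are boundaries. They also obtain expansion in higher codimension for spaces of higher rank~\cite{FL2}, whose lattices are not hyperbolic. We follow the same principle, but use an explicit Morse function, which handles finite and infinite coverings together.

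\section{Ramanujan graphs and Dehn filling}\label{s:tools}

Here we collect the known results needed for Theorem~\ref{t:quotient}. In this section and the next we write $B=B(r)$, $b=|B|$ and $\nu=\nu_r$. How large $r$ has to be may depend on $X$.

Comparing volumes shows that $|B(t)|e^{-(d-1)t}$ lies between two positive constants for $t\geq0$. Hence, for large $r$,
\begin{equation}\label{e:growth}
 |B(tr)|\leq b^{2t}\qquad\text{for all }t\geq1 .
\end{equation}
The rapid decay property of $G$~\cite{Jol,dlH} bounds the norm of $\nu$ in the regular representation by a polynomial in $r$ times $\|\nu\|_2=b^{-1/2}$. For large $r$ this norm is therefore at most $b^{-1/4}$, and
\begin{equation}\label{e:return}
 \nu^{*2m}(g)\leq b^{-m/2}\qquad\text{for all }g\in G,\ m\geq1 .
\end{equation}

For $d\geq2$ and $r\geq1$, the spaces $(\HH^d,\dist/r)$ have a common hyperbolicity constant. The local-to-global principle and the stability of quasi-geodesics~\cite[Chapter~3]{CDP} thus give the following.

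\begin{prop}\label{p:local}
There are absolute positive integers $m_1\geq64$, $L$ and $R$ with this property. Let $r\geq1$, and let $(x_i)_{i\in\Z}$ be a sequence in $\HH^d$ with
\[
 r\bigl(|i-j|/8-8\bigr)\leq\dist(x_i,x_j)\leq2r|i-j|\qquad\text{whenever }|i-j|\leq m_1 .
\]
Then $\dist(x_i,x_j)\geq r(|i-j|/L-L)$ for all $i,j$. If two such sequences are at finite Hausdorff distance, that distance is at most $Rr$.
\end{prop}

Next we recall the Ramanujan graphs of Lubotzky, Phillips and Sarnak~\cite{LPS}, which are the congruence quotients of the $(p+1)$-regular tree defined by the Hamilton quaternions. We need prime power levels, for which see~\cite[Sections~7.3 and~7.4]{Lub}.

\begin{prop}\label{p:LPS}
Let $p\equiv1\pmod4$ be prime. For $N=3,9,27,\ldots$ there are connected $(p+1)$-regular graphs $\Theta(N)$ with at most $N^4$ vertices and girth greater than $2\log_pN$, such that the normalized adjacency operator of $\Theta(N)$ has spectrum in $[-1,2/\sqrt p\,]\cup\{1\}$. For $N'\geq N$, the graph $\Theta(N')$ is a regular covering of $\Theta(N)$.
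\end{prop}

A family of subgroups $H_j\subset G$ is \emph{malnormal} if $H_i\cap gH_jg^{-1}\neq1$ implies $i=j$ and $g\in H_i$.

\begin{prop}\label{p:filling}
Let $H_1,\ldots,H_J$ be a malnormal family of non-trivial free quasiconvex subgroups of $G$. There is a finite set $E\subset G\setminus\{1\}$ with the following property. Let $N_j\subset H_j$ be normal subgroups of finite index which avoid $E$, and let $W$ be the normal closure of their union in $G$. Then $\Gamma=G/W$ is hyperbolic, and $H_n(G;\Q)\to H_n(\Gamma;\Q)$ is an isomorphism for $n\geq3$.
\end{prop}

\begin{proof}
By~\cite[Theorem~7.11]{Bow}, $G$ is hyperbolic relative to the $H_j$. The Dehn filling theorem~\cite[Theorem~1.1]{Osin}, see also~\cite{GM}, gives a finite set $E$ such that the groups $Q_j=H_j/N_j$ embed in $\Gamma$, and $\Gamma$ is hyperbolic relative to them. They are finite, so $\Gamma$ is hyperbolic.

After enlarging $E$, the Cohen--Lyndon theorem of Sun~\cite{Sun} says that $W$ is the free product of the groups $tN_jt^{-1}$, where $1\leq j\leq J$ and $t$ runs through a suitable set of representatives of $G/H_jW$. In particular $W$ is free, and the natural map of $\Q\Gamma$-modules
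\[
 \bigoplus_j\ \Q\Gamma\otimes_{\Q Q_j}H_1(N_j;\Q)\longrightarrow H_1(W;\Q)
\]
is an isomorphism. The left-hand side is projective, because the $Q_j$ are finite. In the Lyndon--Hochschild--Serre spectral sequence $E^2_{s,t}=H_s(\Gamma;H_t(W;\Q))$, the only term with $t>0$ that can be non-zero is therefore $E^2_{0,1}$. This proves the assertion about homology.
\end{proof}

\section{Proof of Theorem~\ref{t:quotient}}\label{s:quotient}

We label many copies of a Ramanujan graph by random elements of $G$. There are enough copies for the labels of short paths to be equidistributed, and few enough for the fundamental groups of the copies to form a malnormal family. We then apply Proposition~\ref{p:filling}.

\subsection{The labelled graph}

With the constants of Proposition~\ref{p:local}, define the absolute constants
\[
 m_2=8R+L+62,\qquad R'=8Lm_2+R,\qquad m_3=8R'+34,\qquad m_*=2m_1+12Lm_3,
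\]
and put $\kappa=1/(20m_*)$.

For large $r$ there is a prime $p\equiv1\pmod4$ with
\begin{equation}\label{e:prime}
 b^{1/(4m_*)}\leq p\leq b^{1/(3m_*)} .
\end{equation}
Let $N$ be the power of $3$ with $p^{m_*/2}\leq N<3p^{m_*/2}$, and let $\Theta=\Theta(N)$. This graph has girth greater than $m_*$, and at most $81b^{2/3}\leq b$ vertices.

Let $\Sigma$ be the disjoint union of $J=b^{13}$ copies of $\Theta$. An edge path is \emph{reduced} if it does not backtrack. A reduced path of length at most $m_*/2$ is determined by its endpoints, so $\Theta$ contains at most $b^2$ such paths, and $\Sigma$ at most $b^{15}$.

Given an element $s_e\in B$ for each oriented edge $e$ of $\Sigma$, put
\[
 \lab(e)=s_e\,s_{\bar e}^{-1},
\]
where $\bar e$ is the reverse of $e$. The label of a path is the product of the labels of its edges. It depends only on the homotopy class of the path relative to its endpoints. A path of length $m$ has label in $B(2mr)$.

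\begin{lem}\label{l:random}
For large $r$, the $s_e$ can be chosen so that the following hold.
\begin{itemize}
\item[(a)] For each reduced path $ee'$ of length two in $\Theta$, and each element of $B^4$, the number of copies in which $(s_e,s_{\bar e},s_{e'},s_{\bar e'})$ equals that element lies between $(1-1/b)b^9$ and $(1+1/b)b^9$.
\item[(b)] If $\alpha$ is a reduced path in $\Sigma$ of length $m$, with $64\leq m\leq m_1$, then $|\lab(\alpha)|>mr/8$.
\item[(c)] Let $\alpha,\beta$ be reduced paths in $\Sigma$, of length $m_2$ and of length at most $3Lm_2$ respectively. If $\lab(\alpha)\in B(Rr)\lab(\beta)B(Rr)$, then $\alpha$ and $\beta$ have an unoriented edge in common.
\item[(d)] If $w$ is the label of a reduced path in $\Sigma$ of length $m_3$, and $z,z'\in B(R'r)$ satisfy $w^{-1}zw=z'$, then $z=1$.
\end{itemize}
\end{lem}

\begin{proof}
Choose the $s_e$ independently and uniformly in $B$. We show that each condition fails with probability at most $1/b$. All paths in the statement have length at most $m_*/2$. Such a reduced path repeats no edge, so if its length is $m$, its label has law $\nu^{*2m}$.

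(a) Each of the numbers in question is binomially distributed with mean $b^9$. By Chebyshev's inequality it differs from the mean by more than $b^8$ with probability at most $b^{-7}$. There are at most $b^2\cdot b^4$ such numbers.

(b) By~\eqref{e:growth} and~\eqref{e:return}, a given path violates the condition with probability at most $b^{m/4}b^{-m/2}\leq b^{-16}$. There are at most $b^{15}$ paths.

(c) If $\alpha$ and $\beta$ have no edge in common, their labels are independent. Given $\lab(\beta)$, the set $B(Rr)\lab(\beta)B(Rr)$ has at most $b^{4R}$ elements. Summing over all pairs gives the bound $b^{30+4R-m_2/2}\leq b^{-1}$.

(d) Fix $z\neq1$ and $z'$. The solutions of $w^{-1}zw=z'$, if there are any, form a coset of the centralizer of $z$. This centralizer is infinite cyclic, and its generator has translation length at least the length $\ell_0$ of a shortest closed geodesic in $X$. So at most $1+4m_3r/\ell_0$ solutions lie in $B(2m_3r)$, and this number is at most $b$ for large $r$. Summing over the paths and over $z,z'$ gives the bound $b^{15+4R'+1-m_3/2}=b^{-1}$.
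\end{proof}

\subsection{Malnormality}

Fix a labelling as in Lemma~\ref{l:random}. Choose a base vertex in the universal covering tree $\widetilde\Theta$. Reading labels in the $j$-th copy of $\Theta$ defines a homomorphism $\phi_j\colon\pi_1(\Theta)\to G$. Reading them along paths from the base vertex defines a map from the vertices of $\widetilde\Theta$ to $G$, also denoted by $\phi_j$, with $\phi_j(hv)=\phi_j(h)\phi_j(v)$. Put $H_j=\phi_j(\pi_1(\Theta))$.

\begin{prop}\label{p:malnormal}
The homomorphisms $\phi_j$ are injective, and $H_1,\ldots,H_J$ is a malnormal family of quasiconvex subgroups of $G$.
\end{prop}

\begin{proof}
Let $(v_t)_{t\in\Z}$ be a geodesic line in $\widetilde\Theta$. By (b), the sequence $\phi_j(v_t)o$ satisfies the hypothesis of Proposition~\ref{p:local}. Any two vertices lie on a line, so $\phi_j$ is a quasi-isometric embedding. Hence $H_j$ is quasiconvex, and the kernel of $\phi_j$ is finite and therefore trivial.

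Suppose that $1\neq x\in H_i\cap gH_jg^{-1}$. Let $(v_t)$ and $(v'_t)$ be the axes in $\widetilde\Theta$ of $\phi_i^{-1}(x)$ and $\phi_j^{-1}(g^{-1}xg)$. Let $\gamma$ and $\gamma'$ be their projections to the $i$-th and $j$-th components of $\Sigma$, and put
\[
 \xi(t)=\phi_i(v_t),\qquad \xi'(t)=g\,\phi_j(v'_t).
\]
Each of these sequences is a finite union of $\langle x\rangle$-orbits, so they are at finite Hausdorff distance. Proposition~\ref{p:local} gives a function $\tau\colon\Z\to\Z$ with
\[
 |\xi(t)^{-1}\xi'(\tau(t))|\leq Rr .
\]
It also gives, for $m\geq2R+L$,
\begin{equation}\label{e:tau}
 |\tau(t+m)-\tau(t)|\leq L(2m+2R+L)\leq3Lm .
\end{equation}

Apply (c) to the part of $\gamma$ from $t$ to $t+m_2$ and the part of $\gamma'$ from $\tau(t)$ to $\tau(t+m_2)$. These paths must share an edge. Thus $i=j$, and for every $t$ there is a path $\eta_t$ of length at most $4Lm_2$ from $\gamma(t)$ to $\gamma'(\tau(t))$. Set
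\[
 z_t=\lab(\eta_t)\,\xi'(\tau(t))^{-1}\xi(t)\in B(R'r).
\]
Consider the loop formed by $\eta_0$, $\eta_{m_3}$, and the parts of $\gamma$ and $\gamma'$ between their endpoints. By~\eqref{e:tau} its length is at most $m_3+3Lm_3+8Lm_2\leq m_*$, so it is null-homotopic. Writing $w=\xi(0)^{-1}\xi(m_3)$, we obtain
\[
 w\lab(\eta_{m_3})=\lab(\eta_0)\,\xi'(\tau(0))^{-1}\xi'(\tau(m_3)),
\]
that is, $wz_{m_3}=z_0w$. By (d), $z_0=1$.

The lift of $\eta_0$ starting at $v_0$ ends at $hv'_{\tau(0)}$ for some $h\in\pi_1(\Theta)$. Since $z_0=1$,
\[
 g\,\phi_i(v'_{\tau(0)})=\xi'(\tau(0))=\xi(0)\lab(\eta_0)=\phi_i(h)\,\phi_i(v'_{\tau(0)}).
\]
Hence $g=\phi_i(h)\in H_i$.
\end{proof}

\subsection{The spectral gap}

Let $E$ be the finite set that Proposition~\ref{p:filling} provides for this family. Put $\Theta'=\Theta(N')$ and $N_j=\phi_j(\pi_1(\Theta'))$. The girth of $\Theta'$ tends to infinity with $N'$, so we may choose $N'\geq N$ such that all the $N_j$ avoid $E$. The resulting quotient $\Gamma$ is hyperbolic and satisfies assertion~(1) of Theorem~\ref{t:quotient}.

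To prove~(2), let $\pi$ be a unitary representation of $\Gamma$, regarded also as a representation of $G$. Let $v$ be a vector, and put $\mathcal D(g)=\|\pi(g)v-v\|^2$.

Pull the labelling of the $j$-th copy of $\Theta$ back to $\Theta'$. Closed paths in $\Theta'$ have trivial label in $\Gamma$. Hence there are elements $\gamma_x\in\Gamma$, indexed by the vertices of $\Theta'$, such that $\gamma_x^{-1}\gamma_y$ is the label of every path from $x$ to $y$. By Proposition~\ref{p:LPS}, the normalized adjacency operator $P$ of $\Theta'$ satisfies
\[
 1-P^2\leq(1+2/\sqrt p)(1-P).
\]
We evaluate this on the vector-valued function $x\mapsto\pi(\gamma_x)v$. A walk of length two is reduced with probability $p/(p+1)$, and otherwise it returns to its starting point. This gives
\begin{equation}\label{e:poincare}
 \frac p{p+1}\ \operatorname*{avg}_{ee'}\mathcal D(\lab(ee'))
 \leq\Bigl(1+\frac2{\sqrt p}\Bigr)\operatorname*{avg}_e\mathcal D(\lab(e)).
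\end{equation}
The averages are over the reduced paths of length two and over the oriented edges of $\Theta'$. They equal the corresponding averages over the $j$-th copy of $\Theta$.

Now average~\eqref{e:poincare} over $j$. Since $\mathcal D\geq0$, condition (a) yields
\[
 \frac p{p+1}\Bigl(1-\frac1b\Bigr)\int\mathcal D\,d\nu^{*4}
 \leq\Bigl(1+\frac2{\sqrt p}\Bigr)\Bigl(1+\frac1b\Bigr)\int\mathcal D\,d\nu^{*2}.
\]
With $T=\pi(\nu)$ we have $\int\mathcal D\,d\nu^{*m}=2\langle(1-T^m)v,v\rangle$. As $v$ is arbitrary and $p\leq b$, it follows for large $r$ that
\[
 1-T^4\leq(1+3/\sqrt p)(1-T^2).
\]
So the spectrum of $T^2$ lies in $[0,3/\sqrt p\,]\cup\{1\}$.

If $1$ is in the spectrum, it is isolated and hence an eigenvalue. By strict convexity an eigenvector is fixed by the support of $\nu^{*2}$. This support contains $B$, which generates $G$ for large $r$. Thus, if $\pi$ has no non-zero invariant vectors, then~\eqref{e:prime} gives
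\[
 \|T\|\leq\sqrt3\,p^{-1/4}\leq\sqrt3\,b^{-1/(16m_*)}\leq b^{-\kappa}
\]
for large $r$. None of the lower bounds on $r$ depends on $\pi$. This proves Theorem~\ref{t:quotient}. \qed

\section{Proof of Theorem~\ref{t:sparse}}\label{s:sparse}

Put $k=d-n\geq3$. We shall enclose the support of the cocycle in a compact domain which has no homology in degree $k$.

Identify $S=H\backslash G$ with the image of the orbit $Go$ in $Y$. Again write $b=|B(r)|$, and let $T$ be the averaging operator
\[
 (TF)(\omega)=\frac1b\sum_{s\in B(r)}F(\omega s),\qquad\omega\in S .
\]
The spectral gap enters only through the following lemma.

\begin{lem}\label{l:majorant}
Let $A>0$ satisfy $A\,\theta_r(Y)\leq1/2$, and let $U\subset S$ be a finite set with $|U|\leq|S|/(16A^2)$. Then there is a finitely supported function $F\geq1_U$ on $S$ with
\[
 A\,TF\leq F+\tfrac12 .
\]
\end{lem}

\begin{proof}
Define an increasing sequence of functions by $F_0=1_U$ and
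\[
 F_{j+1}=1_U+\bigl(A\,TF_j-\tfrac12\bigr)_+ .
\]
We claim that $\|F_j\|_2\leq2|U|^{1/2}$ for all $j$. Assume this for some $j$. Let $\mu_j$ be the mean value of $F_j$ if $S$ is finite, and zero otherwise. By the Cauchy--Schwarz inequality and the bound on $|U|$, we have $A\mu_j\leq1/2$. Hence
\[
 \bigl(A\,TF_j-\tfrac12\bigr)_+\leq A\,|T(F_j-\mu_j)| .
\]
The right-hand side has $\ell^2$-norm at most $A\,\theta_r(Y)\|F_j\|_2\leq|U|^{1/2}$. This proves the claim for $j+1$.

The pointwise limit $F$ lies in $\ell^2(S)$ and satisfies $F=1_U+(A\,TF-\frac12)_+$. This gives both inequalities. The support of $F$ is finite because $TF\in\ell^2(S)$.
\end{proof}

Let $D$ be the diameter of $X$, so that every point of $Y$ lies within distance $D$ of $S$.

\begin{prop}\label{p:domain}
There is a constant $C=C(X,n)$, and for each $r\geq C$ there is a $\delta'>0$, with the following property. Suppose that $\theta_r(Y)\leq C^{-1}e^{-(n+1)r}$, and let $U\subset S$ be a finite set with $|U|\leq\delta'|S|$. Then the closed $D$-neighbourhood of $U$ lies in the interior of a compact submanifold $\Omega\subset Y$ of codimension zero with $H_k(\Omega;\Q)=0$.
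\end{prop}

\begin{proof}
Put $\sigma=k-2\geq1$. Let $\rho$ be the distance from a point of $\HH^d$, and let $g_{\HH}$ be the hyperbolic metric. From $\Hess\cosh\rho=(\cosh\rho)\,g_{\HH}$ we get
\[
 \Hess\,(\cosh\rho)^{-\sigma}
 =\sigma(\cosh\rho)^{-\sigma}\bigl((\sigma+1)\tanh^2\!\rho\ d\rho^2-g_{\HH}\bigr).
\]
The trace of this form on any $k$-dimensional tangent subspace $V$ is at most
\[
 \sigma(\sigma+1-k)(\cosh\rho)^{-\sigma}\leq-(\cosh\rho)^{-\sigma}.
\]

Fix a smooth function $\chi\colon\R\to[0,1]$ which is $1$ on $(-\infty,-1]$ and $0$ on $[0,\infty)$. For $r\geq2D+2$ put
\[
 \psi(t)=\chi(t-r+D)(\cosh t)^{-\sigma}.
\]
On the shell $r-D-1\leq\rho\leq r-D$, the smooth function $\psi(\rho)$ and its Hessian are bounded by a constant times $e^{-\sigma r}$. So there is a constant $C_1=C_1(X,n)>0$ with
\begin{equation}\label{e:kernel}
 \tr_V\Hess\psi(\rho)\leq-\psi(\rho)+C_1e^{-\sigma r}\,1_{\{\rho\leq r-D\}}
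\end{equation}
for all $V$. Set
\[
 a=(\cosh D)^{-\sigma},\qquad A=2C_1e^{-\sigma r}b/a,\qquad\delta'=1/(16A^2).
\]
Since $d-1-\sigma=n+1$, we have $A\leq C_2e^{(n+1)r}$ with $C_2=C_2(X,n)$. Take $C=\max(2C_2,2D+2)$. Then Lemma~\ref{l:majorant} applies, and gives a function $F$. Define
\[
 u(y)=\sum_{g\in G}F(Hg)\,\psi(\dist(y,go)),\qquad y\in\HH^d .
\]
The sum is locally finite and $H$-invariant. It descends to a smooth function $u\geq0$ on $Y$, which has compact support because $F$ has finite support.

Let $y\in\HH^d$, let $g_0$ be any element with $\dist(y,g_0o)\leq D$, and put $\omega=Hg_0$. The term $g=g_0$ shows that
\begin{equation}\label{e:lower}
 u(y)\geq aF(\omega).
\end{equation}
Every $g$ with $\dist(y,go)\leq r-D$ lies in $g_0B(r)$. Summing~\eqref{e:kernel} and then using Lemma~\ref{l:majorant} and~\eqref{e:lower}, we find
\begin{align*}
 \tr_V\Hess u(y)&\leq-u(y)+\frac a2\,A\,(TF)(\omega)\\
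 &\leq-u(y)+\frac a2\Bigl(F(\omega)+\frac12\Bigr)\leq-\frac{u(y)}2+\frac a4 .
\end{align*}
Thus, wherever $u>a/2$, the Hessian of $u$ has negative trace on every $k$-plane.

Choose a regular value $t\in(a/2,a)$ of $u$, and let $\Omega=\{u\geq t\}\subset Y$. By~\eqref{e:lower}, the interior of $\Omega$ contains the closed $D$-neighbourhood of $U$. We finish with the usual Morse theory of $k$-convex functions, compare~\cite{Sha,Wu}. A $C^2$-small perturbation, supported away from $\partial\Omega$, makes $u$ a Morse function on $\Omega$ and preserves the condition on traces. At a critical point, $\Hess u$ then has at most $k-1$ positive eigenvalues. So $-u$ gives a handle decomposition of $\Omega$ with handles of index at most $k-1$, and $H_k(\Omega;\Q)=0$.
\end{proof}

Now let $c$ be a finitely supported $n$-cocycle on $Y$. Let $O$ be the union of the open stars of the simplices in $\supp c$. Its complement is a subcomplex on which $c$ vanishes, so $[c]$ lies in the image of $H^n_c(O;\Q)$.

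Let $U$ be the set of points of $S$ within distance $D$ of $O$. Then $O$ lies in the closed $D$-neighbourhood of $U$, and $|U|\leq C_3|\supp c|$, where $C_3$ depends only on the triangulated manifold $X$. Put $\delta=\delta'/C_3$. If $|\supp c|\leq\delta|S|$, then Proposition~\ref{p:domain} gives a domain $\Omega$ whose interior contains $O$. Hence $[c]$ lies in the image of
\[
 H^n_c(\operatorname{int}\Omega;\Q)\cong H_{d-n}(\Omega;\Q)=0,
\]
where we have used Poincar\'e duality. This proves Theorem~\ref{t:sparse}. \qed

\section{Proof of Theorem~\ref{t:main}}\label{s:main}

We first turn area-contracting maps into sparse cocycles. The maps themselves are not extended to the classifying space. We extend only the chain maps they induce, by the filling argument of~\cite{GrF}.

Two facts about integral currents in $S^n$ are needed. First, for $1\leq j<n$, every $j$-cycle of sufficiently small mass $m$ bounds an integral current of mass at most a constant times $m$, by the Federer--Fleming isoperimetric inequality~\cite[4.4.2]{Fed}. Second, an integral $n$-current is given by an integrable integer-valued multiplicity function, whose $L^1$-norm is the mass, and for a cycle this function is constant~\cite[4.1.28, 4.1.31]{Fed}. In particular, an $n$-cycle of mass less than the volume of $S^n$ is zero.

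\begin{prop}\label{p:cocycle}
Let $M$ be a smoothly triangulated, area-enlargeable closed manifold of dimension $n\geq3$. Let $K$ be a finite CW complex obtained from $M$ by attaching cells of dimension at least three. For every $\eta>0$ there are a connected covering $\overline K\to K$, with set of sheets $S$, and a finitely supported integral cellular $n$-cocycle $c$ on $\overline K$, such that
\[
 |\supp c|\leq\eta|S|\qquad\text{and}\qquad\sum_{e\subset\overline M}c(e)\neq0 .
\]
Here the sum is over the positively oriented $n$-simplices of the preimage $\overline M$ of $M$.
\end{prop}

\begin{proof}
Let $0<\epsilon<1$ be small. Choose $f\colon\overline M\to S^n$ of non-zero degree, constant off a compact set, with $\|\Lambda^2df\|\leq\epsilon$. Since $\pi_1(M)=\pi_1(K)$, the covering $\overline M$ extends to a connected covering $\overline K$ of $K$. Below, $O(\epsilon)$ denotes a bound whose constant depends only on $K$ and the metric of $M$.

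We construct a chain map $\Phi$ from the cellular chains of $\overline K$ to the integral currents in $S^n$. For cells $e$ of dimension at least two, $\Phi(e)$ will have mass $O(\epsilon)$, and will vanish with finitely many exceptions.

For a simplex $e$ of $\overline M$, put $\Phi(e)=f_\#e$. This has the required properties, because $\|\Lambda^jdf\|\leq\epsilon^{j/2}\leq\epsilon$ for $j\geq2$.

The other cells are treated by induction on their dimension $j\geq3$. As $K$ is finite, the cellular boundaries of the cells of $\overline K$ have uniformly bounded $\ell^1$-norm, and each cell occurs in only finitely many of them. Since $j-1\geq2$, it follows that $\Phi(\partial e)$ is a cycle of mass $O(\epsilon)$, and is zero for all but finitely many $j$-cells $e$. If $j\leq n$, let $\Phi(e)$ be a filling of mass $O(\epsilon)$, chosen to be zero when $\Phi(\partial e)=0$. If $j>n$, then $\Phi(\partial e)=0$ for small $\epsilon$, and we put $\Phi(e)=0$.

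For $z\in S^n$ and an $n$-cell $e$, let $c_z(e)\in\Z$ be the multiplicity of $\Phi(e)$ at $z$. For almost every $z$, the cochain $c_z$ is a finitely supported cocycle, and
\[
 \sum_{e\subset\overline M}c_z(e)=\deg f\neq0 .
\]
If $S$ is infinite, any such $c_z$ will do. If $S$ is finite, then integrality gives
\[
 \int_{S^n}|\supp c_z|\,dz\leq\sum_e\int_{S^n}|c_z(e)|\,dz=\sum_e\operatorname{mass}\Phi(e)\leq O(\epsilon)\,|S| .
\]
So for small $\epsilon$ we have $|\supp c_z|\leq\eta|S|$ on a set of points $z$ of positive measure.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Given $n\geq4$, choose $d\geq n+3$ with $\kappa(d-1)>n+1$. By Millson and Raghunathan~\cite{MR}, there is a closed hyperbolic $d$-manifold $X=G\backslash\HH^d$ with $H_n(X;\Q)\neq0$. Let $C$ be the constant of Theorem~\ref{t:sparse}. Choose $r\geq C$ so large that Theorem~\ref{t:quotient} applies and
\[
 |B(r)|^{-\kappa}\leq C^{-1}e^{-(n+1)r}.
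\]
Let $\Gamma$ and $\delta$ be given by the two theorems. Then $\Gamma$ is hyperbolic, and $H_n(\Gamma;\Q)\cong H_n(X;\Q)\neq0$.

Suppose that $M$ is an area-enlargeable closed $n$-manifold with $\pi_1(M)=\Gamma$. Build $B\Gamma$ from $M$ by attaching cells of dimension at least three. Let $q\colon X\to B\Gamma$ be a cellular map inducing $G\to\Gamma$. By Theorem~\ref{t:quotient}~(1), there is a class $\alpha\in H_n(X;\Q)$ with $q_*\alpha=[M]$. Choose a finite subcomplex $K\subset B\Gamma$ which contains $M$ and $q(X)$, and in which this equation already holds.

Let $\overline K$, $S$ and $c$ be given by Proposition~\ref{p:cocycle}, for a value of $\eta$ to be fixed shortly. Let $Y\to X$ be the pullback of $\overline K$ along $q$, and let $\bar q\colon Y\to\overline K$ be the induced map. The covering $Y$ is connected because $G\to\Gamma$ is onto. Its set of sheets is $S$, on which $G$ acts through $\Gamma$. Theorem~\ref{t:quotient}~(2) therefore gives
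\[
 \theta_r(Y)\leq C^{-1}e^{-(n+1)r}.
\]

Each $n$-cell of $\overline K$ occurs in the chain $\bar q_*(e)$ for at most $C_4$ simplices $e$ of $Y$, where $C_4\geq1$ depends only on $q$. Hence $\bar q^*c$ has finite support, of size at most $C_4|\supp c|$. Taking $\eta=\delta/C_4$, we conclude from Theorem~\ref{t:sparse} that
\begin{equation}\label{e:zero}
 [\bar q^*c]=0\in H^n_c(Y;\Q).
\end{equation}

We compare this with the degree by a transfer argument, as in~\cite{BH}. Summing a finitely supported cochain over the lifts of each cell defines homomorphisms
\[
 t_K\colon H^n_c(\overline K;\Q)\to H^n(K;\Q),\qquad t_X\colon H^n_c(Y;\Q)\to H^n(X;\Q)
\]
with $t_X\circ\bar q^*=q^*\circ t_K$. Therefore
\[
 \langle t_X[\bar q^*c],\alpha\rangle=\langle t_K[c],q_*\alpha\rangle=\langle t_K[c],[M]\rangle=\sum_{e\subset\overline M}c(e)\neq0 .
\]
This contradicts~\eqref{e:zero}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:main}]
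Let $\Gamma$ be as in Theorem~\ref{t:main}. By the Pontryagin--Thom construction and Serre's finiteness theorem, framed bordism tensored with $\Q$ is rational homology. So some non-zero class in $H_n(\Gamma;\Q)$ is represented by a map to $B\Gamma$ from a stably framed closed $n$-manifold. The group $\Gamma$ is finitely presented and $n\geq4$. Hence finitely many framed surgeries on $0$-spheres and circles produce a representative $M\to B\Gamma$ of the same class which induces an isomorphism on fundamental groups; see~\cite[Chapter~1]{Wall}.

By Theorem~\ref{t:main}, $M$ is not area-enlargeable, and so it is not enlargeable. By~\cite{Min}, every class in $H^n(\Gamma;\R)$ is represented by a bounded cocycle. Some bounded class therefore evaluates non-trivially on $[M]$, which means that $M$ has positive simplicial volume~\cite{GrV}.
\end{proof}

\end{document}
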